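\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\Hilb}{\mathrm{Hilb}_n}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\End}{\mathrm{End}}
\begin{document}
\title{Layered braids and the $n!$ theorem in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $n!$ theorem over every field and over the integers. In all
characteristics, the isospectral Hilbert scheme of $n$ points in the plane is
normal, Gorenstein and flat of degree $n!$ over the Hilbert scheme. The proof
degenerates a sheaf of differential forms into $n!$ pieces, each obtained from
one factorized state by a layered braid.
\end{abstract}

\section{Introduction and Conclusion}

Pasquier \cite{Pas} builds a space of deformed quantum Hall wave functions from
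a single factorized polynomial, the maximally crossed state. He reaches the
other states by applying braid generators or their inverses, following tangles
whose strands lie one above the other. In the cyclic case, the symmetric ground
state is the sum of all these states. Here we give a loosely analogous
construction on sheaf cohomology, and apply it to the Hilbert scheme of points.

Let $\mu$ be a partition of $n$, with cells $(\alpha_j,\beta_j)\in\mathbb N^2$,
$1\le j\le n$. Garsia and Haiman \cite{GH} introduced the determinant
\begin{equation}
\Delta_\mu=\det\big(x_i^{\alpha_j}y_i^{\beta_j}\big)_{1\le i,j\le n}
\end{equation}
and conjectured that its partial derivatives span a space of dimension $n!$.
Over a general field $\kk$ one replaces derivatives by contractions. A monomial
acts on another one by dividing it, the result being zero if it does not divide.
Let $D_\mu\subset\kk[x,y]=\kk[x_1,y_1,\dots,x_n,y_n]$ be the span of the
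contractions of $\Delta_\mu$. In characteristic zero, rescaling the monomials by
factorials identifies $D_\mu$ with the span of the derivatives.

Let $\Hilb$ be the Hilbert scheme of $n$ points in $\mathbb A^2$. The isospectral
Hilbert scheme $\cX_n\subset\Hilb\times(\mathbb A^2)^n$ is the reduced closure
of the set of ordered configurations of distinct points. Our main result is the
following, for $\kk$ algebraically closed of any characteristic $p$.

\medskip\noindent
{\bf (A)} {\it The variety $\cX_n$ is normal and Gorenstein, it is flat of degree
$n!$ over $\Hilb$, and $\dim D_\mu=n!$ for every $\mu$. Over the integers, the
contractions of $\Delta_\mu$ span a direct summand of $\mathbb Z[x,y]$ of rank
$n!$.}
\medskip

For $p=0$ this is Haiman's theorem \cite{Hai}, from which he deduced the
positivity of Macdonald polynomials. His proof averages over the symmetric
group, so it does not apply as written when $0<p\le n$. The constructions of
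\cite{BK,BFG} in positive characteristic assume $p>n$ or larger. To our knowledge
the small primes, and with them the integral statement, were open.

We deduce (A) from a statement about matrices. Let $\mathfrak C$ be the reduced
variety of pairs $(X,Y)$ of commuting $n\times n$ matrices. Let
$\mathfrak X\subset\mathfrak C\times(\mathbb A^2)^n$ be the closure of the set of
pairs for which $X$ has distinct eigenvalues, together with an ordering
$(x_i,y_i)$ of their joint spectrum.

\medskip\noindent
{\bf (B)} {\it The normalization of $\mathfrak X$ is Gorenstein in every
characteristic.}
\medskip

Ginzburg \cite{Gin} proved (B) over $\mathbb C$ by means of Hodge modules, and
Gordon \cite{Gor} derived Macdonald positivity from it. Sempliner and Yang
\cite{SY} have recently obtained normality and the Cohen--Macaulay property for
commuting schemes themselves. Their results are not used here. We leave open the
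question of whether $\mathfrak X$ is itself normal.

\smallskip
The link with \cite{Pas} is as follows. With weights $q_1z_i/z'_j$ for $X_{ij}$
and $q_2z'_i/z_j$ for $Y_{ij}$, the Hilbert series of the pairs of upper
triangular matrices has the numerator
\begin{equation}
\prod_{i>j}(1-q_1z_i/z'_j)(1-q_2z'_i/z_j).
\end{equation}
Up to a change of parameters and to factors involving only $z$ or only $z'$, this
is the maximally crossed state in $2n$ variables. Letting one subspace of a flag
move in a projective line plays the role of a braid generator. Doing so with a
twist plays the role of its inverse. We break the symmetric object, where the
whole flag moves, into $n!$ words in these operations. The strands of each word
can be given heights, and these heights produce the divisor that makes its
cohomology vanish. This dictionary describes a resemblance, and no identity between
polynomials is needed in the proofs.

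\smallskip
Two sections follow. Section \ref{towers} represents the words by towers of flags
and proves a vanishing theorem for them. Section \ref{iso} turns it into (B), and
then into (A) with the help of Haiman's polygraph theorem. Appendix \ref{two}
works out $n=2$, and appendix \ref{nakano} proves the vanishing criterion that we
use. Since (A) and (B) are known for $p=0$, we assume $p>0$ until section
\ref{integral}.

\subsection{Credits}

The complex of section \ref{problem} is Ginzburg's. Bezrukavnikov and Riche
\cite{BR} obtained Cohen--Macaulay varieties from Koszul complexes on
Bott--Samelson towers by duality, as we do. Our degeneration is a stepwise form
of Brion's degeneration of the diagonal of the flag variety \cite{Bri}, and is
close to Knutson's degeneration of the commuting variety \cite{Knu}. Hecke
recursions for the classes of matrix Schubert cells appear in \cite{KW,KZJ}. The
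sources of the vanishing criterion are given in appendix \ref{nakano}.

\section{Towers of flags}\label{towers}

Put $V=\kk^n$, with basis $e_1,\dots,e_n$, and $N=n(n-1)/2$. All flags are
complete.

\subsection{Representation of words by towers}

Let $W$ be a smooth variety carrying a flag $F$ of subbundles of $V\otimes\cO$,
and put $L_i=F_i/F_{i-1}$. The {\it step} $i$ replaces $W$ by the
$\mathbb P^1$-bundle $W^+$ of flags $F^+$ such that $F^+_j=F_j$ for $j\ne i$. The
section $F^+=F$ is a divisor $D$, which we call a {\it crossing}. The natural map
$L_i^+\to L_{i+1}$ vanishes simply along $D$, so that
\begin{gather}
L_i^+=L_{i+1}(-D),\qquad L^+_{i+1}=L_i(D),\label{strands}\\
\omega_{W^+/W}^{-1}=(L_i^+)^{-1}\otimes L^+_{i+1}
=\cO(D)\otimes\det F_i\otimes(\det F_i^+)^{-1}.\label{canon}
\end{gather}
We picture the lines $L_i$ as strands. At a crossing, the strand which goes up
acquires $+D$ and the strand which goes down acquires $-D$.

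We use two flags, the {\it source} $F$ and the {\it target} $F'$. A {\it tower}
is a succession of steps, each performed on one of them. We write $\partial$ for
the sum of all its crossings, and $\partial^-$ for the sum of its source
crossings. Over a tower $W$ lies the vector bundle
\begin{equation}
Z(W)=\{X\in\End V:\ XF_i\subset F'_i\ \text{ for all }i\},
\end{equation}
where $F,F'$ are the last flags. Let $\Theta_i\subset Z(W)$ be the divisor on
which the induced map $L_i\to L'_i$ vanishes. The crossings and the $\Theta_i$
form a divisor with simple normal crossings.

\subsection{The vanishing property}

Let $\kappa=(k_1,\dots,k_r)$ be a sequence of distinct elements of
$\{1,\dots,n\}$, with $0\le r\le n$. Let $c_a$ be the rank of $k_a$, in
increasing order, within $\{1,\dots,n\}\setminus\{k_1,\dots,k_{a-1}\}$. The
{\it block} $a$ consists of
\begin{equation}
\begin{array}{ll}
\text{the source steps}& a,\ a+1,\ \dots,\ a+c_a-2,\\
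\text{the target steps}& n-a,\ n-a-1,\ \dots,\ c_a.
\end{array}
\end{equation}
Either list may be empty, and together they contain $n-a$ steps.

Put $V^r=\langle e_{r+1},\dots,e_n\rangle$. A pair of flags $(G,G')$ of $V^r$
defines two flags of $V$:
\begin{equation}\label{initial}
\begin{split}
&\langle e_1\rangle\subset\dots\subset\langle e_1,\dots,e_r\rangle\subset
\langle e_1,\dots,e_r\rangle+G_1\subset\dots\subset V,\\
&G'_1\subset\dots\subset G'_{n-r}=V^r\subset V^{r-1}\subset\dots\subset V.
\end{split}
\end{equation}
We take them as source and target, and perform the blocks $r,r-1,\dots,1$ in this
order. Let $W_\kappa$ be the resulting tower over the variety of pairs with
$G=G'$. It has dimension $N$. Put $Z_\kappa=Z(W_\kappa)$, of dimension $n^2$, and
$D_\kappa=\partial+\sum_i\Theta_i$. We shall prove that every $\kappa$ has the
property
\begin{equation}
{\rm(V):}\qquad
H^j\big(Z_\kappa,\ \Omega^i(\log D_\kappa)(-\partial^-)\big)=0
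\quad\text{for }i+j>n^2.
\end{equation}
The case we need is the empty sequence, where $W_\kappa$ is the flag variety and
$F=F'$. We reach it by descending induction on $r$.

\subsection{The layered words}\label{layered}

Take $r=n$. The tower $W=W_\kappa$ then starts from a point, with flags $F^0$ and
$F'^0$ adapted to $(e_1,\dots,e_n)$ and $(e_n,\dots,e_1)$. Put $Z=Z_\kappa$. It
is closed in $W\times\End V$, hence projective over an affine variety. We verify
the hypotheses of the following criterion, proved in appendix \ref{nakano}.

\medskip\noindent
{\bf (C)} {\it Let $Z$ be a smooth Frobenius split variety, projective over an
affine variety. Let $D$ be a simple normal crossing divisor and $A$ an ample
$\mathbb Q$-divisor supported on $D$. Then
$H^j(Z,\Omega^i(\log D)(\lfloor A\rfloor))=0$ for $i+j>\dim Z$.}

\subsubsection{Heights of the strands}

Give the label $a$ to the strand starting at position $a$ in the source, and to
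the strand starting at position $n+1-a$ in the target. The blocks $b>a$ do not
move them. Block $a$ moves the first one up across $c_a-1$ strands and the second
one down across $n-a+1-c_a$ strands. All the strands crossed have labels greater
than $a$.

By descending induction on $a$, after block $a$ the strands $a,\dots,n$ stand in
both flags in the same relative order as $k_a,\dots,k_n$. Thus strand $a$ ends at
position $k_a$ on both sides. Two labels $a<b$ cross exactly once, in the source
if $k_b<k_a$ and in the target otherwise. Call this crossing $D_{ab}$.

The divisor $\Theta_i$ has class $L'_i\otimes L_i^{-1}$. By (\ref{strands}),
whichever side the crossings are on,
\begin{equation}
\Theta_{k_a}\sim\sum_{b<a}D_{ba}-\sum_{b>a}D_{ab}.
\end{equation}
Give strand $a$ the height $n+1-k_a$, and sum these relations with the heights as
coefficients. We find that
\begin{equation}\label{heights}
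\Pi=\sum_a(n+1-k_a)\,\Theta_{k_a}+\sum_{a<b}(k_b-k_a)\,D_{ab}
\end{equation}
is a principal divisor. Its coefficients are negative on the source crossings and
positive on all other components of $D_\kappa$.

Each step is a $\mathbb P^1$-bundle having its crossing as a section, so the
crossings generate the Picard group of $W$. Choose an ample divisor $A_0$ on $W$
supported on $\partial$. Its pull-back to $Z$ is ample. For $m$ large and then
$\varepsilon>0$ small and rational, $A=\varepsilon(A_0+m\Pi)$ is ample and
$\lfloor A\rfloor=-\partial^-$.

\subsubsection{The factorized state and the splitting}

Multiplying (\ref{canon}) over all steps gives
\[
\omega_W^{-1}=\cO(\partial)\otimes\bigotimes_i(\det F_i\otimes\det F'_i)^{-1}.
\]
The bundle $Z\to W$ is filtered by the lines $L'_i\otimes L_j^{-1}$ with
$i\le j$, so its determinant is $\bigotimes_i\det F_i\otimes\det F'_i$. Therefore
$\omega_Z^{-1}=\cO(\partial)$.

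Write $X$ in the bases adapted to $F^0$ and $F'^0$. Let $\delta_m$ be its minor
on the first $m$ rows and the last $m$ columns. Multiply the canonical section of
$\cO(\partial)$ by $\delta_1\cdots\delta_n$. The $(p-1)$-st power of this section
of $\omega_Z^{-1}$ defines an $\cO$-linear map $\varphi:\Fr_*\cO_Z\to\cO_Z$. In
coordinates, $\varphi$ retains the monomials all of whose exponents are congruent
to $-1$ modulo $p$ \cite[\S1.3]{BrK}. We show that $\varphi(1)$ is a nonzero
constant.

Represent each step $i$ by a matrix $1+\epsilon E_{i+1,i}$. This gives an open
chart $X=u'X_0u^{-1}$, where $X_0$ is upper triangular and $u,u'$ are the
products of these matrices. The crossings have the equations
$\epsilon_1,\dots,\epsilon_N$. Up to a nonzero constant, we must examine
\begin{equation}\label{split}
(\epsilon_1\cdots\epsilon_N\,\delta_1\cdots\delta_n)^{p-1}.
\end{equation}
It is homogeneous of degree $(p-1)n(n+1)/2$ in the $n(n+1)/2$ entries of $X_0$.
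In a retained monomial each of these entries thus has exponent exactly $p-1$.
Hence $\varphi(1)$ does not depend on $X_0$. It comes from the projective variety
$W$, and is constant.

We evaluate it at $\epsilon=0$, where $X=X_0$. Order the entries of $X_0$
lexicographically, row by row. The leading monomial of $\delta_m$ is the product
of the entries of the $(n-m)$-th superdiagonal. So the leading monomial of
$\delta_1\cdots\delta_n$ is the product of all the entries of $X_0$, with
coefficient $1$. This gives $\varphi(1)\ne0$, and $Z$ is Frobenius split.

By (C), property (V) holds for $r=n$.

\subsection{The recursion}\label{recursion}

Let $r<n$ and $m=n-r$, and assume (V) for all sequences of length $r+1$. Let
$g_t\in\End V^r$ multiply $e_{r+1}$ by $t$ and fix the other basis vectors. We
deform the condition $G=G'$ into
\begin{equation}
\cG=\{(t,G,G'):\ g_tG_c\subset G'_c\ \text{ for }1\le c\le m\}.
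\end{equation}

The triples $(g,G,G')$ with $gG_c\subset G'_c$ form a vector bundle over the
pairs of flags. On it, $\det g$ is the product of the $m$ induced diagonal
entries, and defines a simple normal crossing divisor. The map
$(t,\alpha,\beta)\mapsto\alpha g_t\beta^{-1}$ from
$\mathbb A^1\times GL_m\times GL_m$ to $\End V^r$ is smooth. The base change of
the variety of triples along it is $\cG\times GL_m\times GL_m$. Therefore $\cG$
is smooth, and $t=0$ is a reduced simple normal crossing divisor
$\cG_1+\dots+\cG_m$. Here $\cG_c$ is defined by $g_0G_c\subset G'_{c-1}$.

The map $g_0$ has kernel $\langle e_{r+1}\rangle$ and image $V^{r+1}$. On $\cG_c$
we therefore have $e_{r+1}\in G_c$ and $g_0G_c=G'_{c-1}$. We obtain a flag $G''$
of $V^{r+1}$ by setting
\[
G''_i=G'_i\quad(i\le c-1),\qquad G''_i=g_0G_{i+1}\quad(i\ge c-1).
\]
Given $G''$, it remains to choose
\[
\begin{array}{ll}
G_{i-1}\subset G_i\subset g_0^{-1}G''_i&\text{for }i=1,\dots,c-1,\\
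G''_{i-1}\subset G'_i\subset G'_{i+1}&\text{for }i=m-1,\dots,c.
\end{array}
\]
These are exactly the steps of the block $r+1$ with $c_{r+1}=c$, performed on the
flags (\ref{initial}) attached to $(G'',G'')$. For $c'<c$, the divisor $\cG_{c'}$
meets $\cG_c$ where $G_{c'}=g_0^{-1}G''_{c'-1}$. For $c'>c$, it meets $\cG_c$
where $G'_{c'-1}=G''_{c'-1}$. Thus the components with $c'<c$ cut out the new
source crossings, and those with $c'>c$ cut out the new target crossings.

Now perform the blocks $r,\dots,1$ of $\kappa$ over $\cG$. We get a tower
$\mathcal W$, projective and flat over $\mathbb A^1$, and we put
$\mathcal Z=Z(\mathcal W)$. For $t\ne0$, the fibre of $\mathcal Z$ is isomorphic
to $Z_\kappa$, together with all its divisors. Indeed, extend $g_t$ to $V$ by the
identity, and apply it to the target flags and to $X$. The fibre at $t=0$ is
$Z_1+\dots+Z_m$, where $Z_c=Z_{\kappa'}$ and $\kappa'$ is the extension of
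$\kappa$ with $c_{r+1}=c$.

Let $\mathcal D$ be the sum of the $Z_c$, the crossings and the $\Theta_i$.
Consider the locally free sheaf
\begin{equation}
\mathcal E^i=\Lambda^i\big(\Omega^1_{\mathcal Z}(\log\mathcal D)/
\cO\,d\log t\big)(-\partial^-),
\end{equation}
where $\partial^-$ refers to the blocks $r,\dots,1$. On a fibre with $t\ne0$, it
is the sheaf occurring in (V) for $\kappa$. Its restriction to $t=0$ has a
filtration with quotients
\begin{equation}\label{pieces}
\mathcal E^i|_{Z_c}(-Z_1-\dots-Z_{c-1}),\qquad 1\le c\le m.
\end{equation}
Since $d\log t$ has residue $1$ along $Z_c$, the relative logarithmic forms
restrict to $\Omega^1_{Z_c}(\log D_{\kappa'})$. The extra twist in (\ref{pieces})
is by the new source crossings. So (\ref{pieces}) is the sheaf occurring in (V)
for $\kappa'$. It follows that $H^j(\mathcal E^i|_{t=0})=0$ for $i+j>n^2$.

Finally, the dilations of $X$ split the direct image of $\mathcal E^i$ on
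$\mathcal W$ into a sum of vector bundles of finite rank. By semicontinuity, the
vanishing for each of them holds at some $t\ne0$. All these fibres are
isomorphic, so (V) holds for $\kappa$.

\section{Isospectral varieties}\label{iso}

\subsection{Statement of the problem}\label{problem}

On the flag variety, let $\mathfrak n\subset\mathfrak b\subset\mathfrak g$ be the
bundles of strictly triangular, triangular and arbitrary endomorphisms. The trace
form identifies $\mathfrak g/\mathfrak b$ with $\mathfrak n^*$. Let $\mathcal V$
be the total space of $\mathfrak b\oplus\mathfrak b$. Its points are triples
$(F,X,Y)$, and the diagonal entries $x_i,y_i$ are functions on it. The commutator
$[X,Y]$ is a section of $\mathfrak n$. Let $K=\Lambda^\bullet\mathfrak n^*$ be
its Koszul complex, in degrees $-N,\dots,0$, and put
\begin{equation}
M=R\Gamma(\mathcal V,K),\qquad S=\kk[X,Y].
\end{equation}
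This is a complex of $S[x,y]$-modules. Its cohomology is finite over $S$ and
supported on $\mathfrak C$. The variety $\mathfrak C$ is irreducible of dimension
$n^2+n$ \cite{MT}. We want to show that $M$ is a Cohen--Macaulay module, and to
identify it with the coordinate ring of the normalization of $\mathfrak X$.

\subsection{Vanishing and duality}

For the empty sequence, $Z_\kappa$ is the total space $\tilde{\mathfrak g}$ of
$\mathfrak b$. The map $x:\tilde{\mathfrak g}\to\mathbb A^n$ is smooth, of
relative dimension $2N$, and $\Theta_i=\{x_i=0\}$. Put $\Theta=\sum\Theta_i$, and
let $\Omega^i_{\rm rel}$ denote the forms relative to $x$. There is an exact
sequence
\[
0\to\Omega^i_{\rm rel}\to\Omega^{i+n}(\log\Theta)\to Q\to0,
\]
where $Q$ is filtered by copies of the $\Omega^{i'}_{\rm rel}$ with $i'>i$. Since
$n^2=2N+n$, property (V) and descending induction on $i$ give
\begin{equation}\label{rel}
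H^j(\tilde{\mathfrak g},\Omega^i_{\rm rel})=0\quad\text{for }i+j>2N.
\end{equation}

The relative tangent bundle $T$ is an extension of $\mathfrak g/\mathfrak b$ by
$\mathfrak n$. Its determinant is trivial, so
$\Lambda^mT\cong\Omega_{\rm rel}^{2N-m}$, and (\ref{rel}) says that
$H^j(\Lambda^mT)=0$ for $j>m$.

On $\tilde{\mathfrak g}\times\End V$, the form ${\rm tr}(Y\,dX)$ is a linear map
$T\to\cO$. Its restriction to $\mathfrak n$ is a regular section with zero scheme
$\mathcal V$. On $\mathcal V$, it induces the map
$\xi\mapsto{\rm tr}(\xi[X,Y])$ on $\mathfrak g/\mathfrak b$. Hence its Koszul
complex $\Lambda^\bullet T$ is quasi-isomorphic to $K$. We conclude that
\begin{equation}\label{neg}
H^j(M)=0\quad\text{for }j>0.
\end{equation}

The variety $\mathcal V$ has dimension $3N+2n$, and
$\omega_{\mathcal V}=(\det\mathfrak n)^{-1}$. Also
$K^\vee=K\otimes\det\mathfrak n[-N]$. Grothendieck duality for the projective map
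$\mathcal V\to{\rm Spec}\,S$ therefore gives an $S[x,y]$-linear isomorphism
\begin{equation}\label{dual}
R{\rm Hom}_S(M,S)\cong M[-2N].
\end{equation}
The cohomology of $M$ is supported in codimension $2N$. By (\ref{neg}), the left
side of (\ref{dual}) lies in degrees $\ge2N$, so $M$ lies in degrees $\ge0$. Thus
$M$ is a module, and ${\rm Ext}^j_S(M,S)=0$ for $j\ne2N$. It is a
Cohen--Macaulay module of dimension $n^2+n$.

\subsection{The normalization of $\mathfrak X$}\label{normalization}

Call a matrix regular if it has a cyclic vector. The pairs in $\mathfrak C$ for
which neither $X$ nor $Y$ is regular form a set of codimension at least two. To
see this, fix the Jordan type of $X$, with $s$ distinct eigenvalues. The
corresponding pairs form a family of dimension $s+n^2$. If $X$ is not regular,
then $s\le n-1$, with equality only when $X$ is diagonalizable with one double
eigenvalue. This last family is irreducible, and contains pairs with $Y$ regular.

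Where $X$ has distinct eigenvalues, the section $[X,Y]$ of $\mathfrak n$ is
transversal, and its zero scheme is the corresponding open part of $\mathfrak X$.
The only associated prime of $M$ over $S$ is the generic point of $\mathfrak C$.
So $M$ embeds in the function field of $\mathfrak X$. The image contains $1$ and
is stable under the $x_i,y_i$. The embedding factors through the ring of
functions on the zero scheme of $[X,Y]$, which is finite over $S$. Hence
\begin{equation}
\cO(\mathfrak X)\subset M\subset\cO(\tilde{\mathfrak X}),
\end{equation}
where $\tilde{\mathfrak X}$ is the normalization.

Where $X$ is regular, $Y$ is a unique polynomial in $X$ of degree less than $n$.
There $\mathfrak X$ is obtained by adjoining the ordered roots of the
characteristic polynomial of $X$. It is smooth, because the characteristic
polynomial is a smooth map on regular matrices. The same holds where $Y$ is
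regular. So the two inclusions are equalities outside codimension two. As $M$ is
Cohen--Macaulay, $M=\cO(\tilde{\mathfrak X})$.

By (\ref{dual}), the canonical module of this ring is isomorphic to it over
$\cO(\mathfrak X)$. Both modules being torsion free, the isomorphism is linear
over $\cO(\tilde{\mathfrak X})$. This proves (B).

\smallskip
The scheme $\Hilb$ is smooth and irreducible \cite{Fog}. Let $B$ be its
tautological bundle, with fibre $\kk[a,b]/I$ at the ideal $I$. The frame bundle of
$B$ is the open subset $U\subset\mathfrak C\times V$ where the vector is cyclic
for $(X,Y)$. The pull-back of $\cX_n$ to $U$ is the corresponding open subset of
$\mathfrak X\times V$. Normalization commutes with smooth base change. So the
normalization $\tilde\cX_n$ is Cohen--Macaulay. It is finite over the smooth
variety $\Hilb$, and therefore flat, of degree $n!$.

\subsection{Normality of $\cX_n$}

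For $l\ge0$, map $\kk[x,y,a_1,b_1,\dots,a_l,b_l]$ to $\prod_f\kk[x,y]$, the
product being over all maps $f:\{1,\dots,l\}\to\{1,\dots,n\}$, by
\[
a_j\mapsto(x_{f(j)})_f,\qquad b_j\mapsto(y_{f(j)})_f.
\]
The image $R$ is the coordinate ring of the polygraph. We use Haiman's theorem
that {\it $R$ is a free $\kk[y_1,\dots,y_n]$-module}. This is Theorem 4 of
\cite{Hai}, which is extended to every ground ring in \S4.12 of that paper.

Evaluation at the $n$ ordered points maps $B$ to $\cO^n$. It is an isomorphism
over the configurations of distinct points, whose complement in
$(\mathbb A^2)^n$ has codimension two. A section of $B^{\otimes l}$ on
$\tilde\cX_n$ is thus determined by a family of polynomials $(s_f)$. The elements
of $R$ arise in this way from sections defined on $\cX_n$. We claim that
\begin{equation}\label{poly}
H^0(\tilde\cX_n,B^{\otimes l})=R.
\end{equation}
Since $R$ is free, it is enough to show that a section $s$ lies in
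$R_{\mathfrak q}$ for every prime $\mathfrak q$ of height at most one in
$\kk[y]$. If $\mathfrak q$ contains no difference $y_i-y_j$, Lagrange
interpolation in the $b_j$ shows that $R_{\mathfrak q}$ is the whole product.

Otherwise we may take $\mathfrak q=(y_1-y_2)$. The indicator functions of the
conditions $f(j)=i$, for $i\ge3$, still belong to $R_{\mathfrak q}$. We may
therefore restrict to the maps $f$ which take values in $\{1,2\}$ on a given set
$\Sigma$, and prescribed values $\ge3$ elsewhere. Let $\chi_j$ be the indicator
of $f(j)=2$. On this set of maps we can write
\begin{equation}
s=\sum_{J\subset\Sigma}s_J\prod_{j\in J}\chi_j,\qquad s_J\in\kk[x,y].
\end{equation}

Let $\cO_v\subset\kk(x,y)$ be the valuation ring of the order of vanishing along
$\mathfrak p=(x_1-x_2,y_1-y_2)$, with uniformizer $\varpi$. Evaluation at the $n$
points maps $\cO_v[a,b]$ onto
\[
\{z\in\cO_v^n:\ z_1\equiv z_2\bmod\varpi\}.
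\]
This algebra is free of rank $n$. It defines an $\cO_v$-point of $\cX_n$, which
lifts to $\tilde\cX_n$, and it is the pull-back of $B$ to that point. It follows
that $s_J$ has valuation at least $|J|$, which means $s_J\in\mathfrak p^{|J|}$.
On the maps considered, we have
\[
(x_2-x_1)\chi_j=a_j-x_1,\qquad(y_2-y_1)\chi_j=b_j-y_1\qquad(j\in\Sigma).
\]
So every term of $s$ is a polynomial in $x,y,a,b$. This proves (\ref{poly}).

The line bundle $\Lambda^nB$ is ample, being the Pl\"ucker bundle of an embedding
of $\Hilb$ in a Grassmannian. Choose $d$ such that $(\Lambda^nB)^{\otimes d}$ is
generated by its sections on $\tilde\cX_n$. Antisymmetrization gives a map
\begin{equation}
(\Lambda^nB)^{\otimes d}\longrightarrow B^{\otimes nd},
\end{equation}
which is a locally split injection in every characteristic. By (\ref{poly}), the
image of each generating section is defined on $\cX_n$. By the local splitting,
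so is the section itself. The structure sheaves of $\cX_n$ and $\tilde\cX_n$
therefore coincide, and $\cX_n$ is normal.

\subsection{The pairing and the dimension of $D_\mu$}

Let $\cP$ be the direct image of $\cO_{\cX_n}$ on $\Hilb$. We now know that it is
a vector bundle of rank $n!$. By the definition of $\cX_n$, the map
\[
B^{\otimes n}\to\cP,\qquad
h_1\otimes\dots\otimes h_n\mapsto\prod_ih_i(x_i,y_i)
\]
is surjective. The exterior product $B^{\otimes n}\to\Lambda^nB$ factors through
it over the configurations of distinct points, hence everywhere. This gives a map
$\phi:\cP\to\Lambda^nB$. We show that the pairing $\phi(gh)$ is perfect.

Consider the open set where $1,a,\dots,a^{n-1}$ is a basis of $B$. There $y_i$ is
a polynomial in $x_i$. So $\cP$ is a quotient of the algebra obtained by
adjoining the ordered roots $x_i$ of the characteristic polynomial of $a$. The
two have rank $n!$, and are equal. In the frame $a^{n-1}\wedge\dots\wedge1$, the
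map $\phi$ is the maximal divided difference
\[
\phi(h)=\prod_{i<j}(x_i-x_j)^{-1}\sum_{w\in S_n}{\rm sgn}(w)\,w(h).
\]
For this form, the Schubert polynomials have a dual basis with integer
coefficients \cite[Ch.~V]{Mac}. The pairing is thus perfect on this open set, and
likewise on the one defined by $b$. By section \ref{normalization}, the
complement of their union has codimension at least two. The determinant of the
pairing is a section of a line bundle, so it vanishes nowhere.

It follows that $\cP^\vee\cong\cP\otimes(\Lambda^nB)^{-1}$ as a $\cP$-module, and
$\cX_n$ is Gorenstein.

Finally, take the monomial ideal $I_\mu$, whose quotient has the basis
$a^{\alpha_j}b^{\beta_j}$. The fibre of $\cP$ at $I_\mu$ is a quotient of
$\kk[x,y]$. The value of $\phi$ on a monomial is $\pm1$ if its pairs of exponents
enumerate the cells of $\mu$, and $0$ otherwise. This value is the coefficient of
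the monomial in $\Delta_\mu$. So $\phi(gh)$ is the constant term of the
contraction of $\Delta_\mu$ by $gh$. The rank of this bilinear form on
$\kk[x,y]$ is $\dim D_\mu$. Since the form is perfect on the fibre,
$\dim D_\mu=n!$.

\subsubsection{The integral case}\label{integral}

The coefficients of the contractions of $\Delta_\mu$ by monomials form a finite
integer matrix. We have shown that it has rank $n!$ modulo every prime. Its Smith
normal form therefore has $n!$ entries equal to $1$, and no other nonzero entry.
This completes the proof of (A).

The bundle $\cP$ also exists over the integers. On the Hilbert scheme over
$\mathbb Z$, which is smooth, multiplication followed by the exterior product
defines a map
\[
B^{\otimes n}\to(B^{\otimes n})^\vee\otimes\Lambda^nB.
\]
It has rank $n!$ at every closed point, hence at every point. Its image is a
locally free algebra of rank $n!$ whose formation commutes with base change, and
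which reduces to $\cP$ modulo each prime.

\appendix

\section{Explicit construction for $n=2$}\label{two}

Write $G_1=\langle\alpha e_1+\beta e_2\rangle$ and
$G'_1=\langle\alpha'e_1+\beta'e_2\rangle$. The first family of section
\ref{recursion} is
\[
\cG=\{\alpha'\beta=t\,\alpha\beta'\}\subset
\mathbb A^1\times\mathbb P^1\times\mathbb P^1.
\]
At $t=0$ the diagonal breaks into two lines.

On $\beta=0$, the source is fixed and the target moves. This is $\kappa=(1,2)$,
with one target crossing $D$. The entry $X_{11}$ has the divisor $\Theta_1+D$,
and $\det X$ has the divisor $\Theta_1+\Theta_2$. So (\ref{heights}) is
\[
\Pi=2\Theta_1+\Theta_2+D={\rm div}(X_{11}\det X).
\]

On $\alpha'=0$, the target is fixed and the source moves. This is $\kappa=(2,1)$,
with one source crossing $D$. Now $X_{11}$ has the divisor $\Theta_2+D$, and
\[
\Pi=2\Theta_1+\Theta_2-D={\rm div}\big((\det X)^2/X_{11}\big).
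\]
The first piece is untwisted and the second is twisted by $-D$, as the signs in
$\Pi$ require. They correspond to the braid generator and to its inverse.

\section{Logarithmic vanishing on split varieties}\label{nakano}

We prove (C). Without logarithmic poles, the decomposition used below is due to
Bhatt and to Vologodsky, and its application to split varieties to Petrov
\cite{Pet}. Ishizuka and Yoshikawa \cite{IY} treat logarithmic complexes as well.
The passage from decomposition to vanishing follows Deligne, Illusie and Raynaud
\cite{DI}, and Hara \cite{Hara}. We give a direct argument for the statement we
need.

Write $\Omega^i$ for $\Omega_Z^i(\log D)$, and put $C=\Fr_*\Omega^\bullet$. We
use two known facts. The Cartier isomorphism gives
$\mathcal H^i(C)\cong\Omega^i$ \cite[Thm.~7.2]{Katz}. For an integral divisor $E$
with $0\le E\le(p-1)D$, the inclusion $C\to\Fr_*(\Omega^\bullet(E))$ is a
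quasi-isomorphism \cite[Lemma 3.3]{Hara}.

We first show that $\Fr^*C=\cO\otimes_{\cO^p}\Omega^\bullet$ is isomorphic, in
the derived category, to the sum of its shifted cohomology sheaves. Let
$\mathcal A$ be the sheaf of rings obtained from $\cO\otimes_{\cO^p}\cO$ by
adjoining $z^{-1}\otimes z$, for the local equations $z$ of the components of
$D$. Put $C^+=\mathcal A\cdot\Fr^*C$.

Take \'etale coordinates $z_1,\dots,z_d$ with $D=\{z_1\cdots z_e=0\}$, and set
\[
\eta_i=z_i^{-1}\otimes z_i-1\quad(i\le e),\qquad
\eta_i=1\otimes z_i-z_i\otimes1\quad(i>e).
\]
For $i\le e$ we have $d\eta_i=(1+\eta_i)\,d\log z_i$, and $1+\eta_i$ is a unit.
Therefore
\begin{equation}\label{local}
C^+=\cO[\eta_1,\dots,\eta_d]/(\eta_1^p,\dots,\eta_d^p)\otimes
\Lambda(d\eta_1,\dots,d\eta_d).
\end{equation}
Both $\Fr^*C$ and $C^+$ split according to the exponents modulo $p$ of
$z_1,\dots,z_e$ in the second tensor factor. The summands with a nonzero exponent
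are acyclic, and the remaining summand is the same in both. So $\Fr^*C\to C^+$ is
a quasi-isomorphism.

Let $\mathcal J$ be the kernel of the multiplication $\mathcal A\to\cO$. It is
generated by the $\eta_i$. The sheaves $\mathcal J^{m-i}C^{+,i}$ form a globally
defined subcomplex $C^+_m$, nonpositive powers of $\mathcal J$ being read as
$\mathcal A$. Grade (\ref{local}) by giving degree one to $\eta_i$ and $d\eta_i$.
Then $C_m^+$ is the part of degree at least $m$.

The sheaf $\mathcal H^i(C^+)$ is spanned by the products of $i$ forms
$\eta_j^{p-1}d\eta_j$, so it lies in degree $pi$. Hence $C^+_{pi}$ has no
cohomology below $i$, and its $i$-th cohomology is $\mathcal H^i(C^+)$. The
truncations $\tau_{\le i}C^+_{pi}\to C^+$ give the required decomposition.

It follows that $\Fr_*\Fr^*C=C\otimes\Fr_*\cO$ decomposes. Since $Z$ is split,
$C$ is a direct summand of it. Composing
\[
\mathcal H^i(C)[-i]\to\mathcal H^i(C\otimes\Fr_*\cO)[-i]\to
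C\otimes\Fr_*\cO\to C
\]
we obtain $C\cong\bigoplus_i\Omega^i[-i]$.

Call a line bundle $L$ {\it good} if $H^j(\Omega^i\otimes L)=0$ for $i+j>d$. For
$E$ as above,
\begin{equation}
\bigoplus_{i+j=m}H^j(\Omega^i\otimes L)\cong
\mathbb H^m\big(\Fr_*(\Omega^\bullet(E))\otimes L\big).
\end{equation}
The terms of the complex on the right have the cohomology groups
$H^j(\Omega^i\otimes L^p(E))$. So $L$ is good whenever $L^p(E)$ is.

Put $L_s=\cO(\lfloor p^sA\rfloor)$. Then $L_{s+1}=L_s^p(E)$ for some $E$ with
$0\le E\le(p-1)D$. The divisors $p^sA$ have only finitely many fractional parts,
so $L_s$ is good for large $s$ by Serre vanishing. By descending induction $L_0$
is good, which is (C).

\begin{thebibliography}{99}

\bibitem{Pas} V. Pasquier, Incompressible representations of the
Birman-Wenzl-Murakami algebra, Ann. Henri Poincar\'e 7 (2006).

\bibitem{GH} A. Garsia and M. Haiman, A graded representation model for
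Macdonald's polynomials, Proc. Nat. Acad. Sci. USA 90 (1993).

\bibitem{Hai} M. Haiman, Hilbert schemes, polygraphs and the Macdonald positivity
conjecture, J. Amer. Math. Soc. 14 (2001).

\bibitem{BK} R. Bezrukavnikov and D. Kaledin, McKay equivalence for symplectic
resolutions of quotient singularities, Proc. Steklov Inst. Math. 246 (2004).

\bibitem{BFG} R. Bezrukavnikov, M. Finkelberg and V. Ginzburg, Cherednik algebras
and Hilbert schemes in characteristic $p$, Represent. Theory 10 (2006).

\bibitem{Gin} V. Ginzburg, Isospectral commuting variety, the Harish-Chandra
$D$-module, and principal nilpotent pairs, Duke Math. J. 161 (2012).

\bibitem{Gor} I. Gordon, Macdonald positivity via the Harish-Chandra $D$-module,
Invent. Math. 187 (2012).

\bibitem{SY} J. Sempliner and X. Yang, On the normality of the commuting scheme,
arXiv:2609.27360.

\bibitem{BR} R. Bezrukavnikov and S. Riche, Affine braid group actions on derived
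categories of Springer resolutions, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{Bri} M. Brion, The behaviour at infinity of the Bruhat decomposition,
Comment. Math. Helv. 73 (1998).

\bibitem{Knu} A. Knutson, Some schemes related to the commuting variety,
J. Algebraic Geom. 14 (2005).

\bibitem{KW} J. Koncki and A. Weber, Hecke algebra action on twisted motivic
Chern classes and K-theoretic stable envelopes, arXiv:2301.12746.

\bibitem{KZJ} A. Knutson and P. Zinn-Justin, Generic pipe dreams, lower-upper
varieties, and Schwartz-MacPherson classes, arXiv:2411.11208.

\bibitem{BrK} M. Brion and S. Kumar, Frobenius splitting methods in geometry and
representation theory, Birkh\"auser (2005).

\bibitem{MT} T. Motzkin and O. Taussky, Pairs of matrices with property L, II,
Trans. Amer. Math. Soc. 80 (1955).

\bibitem{Fog} J. Fogarty, Algebraic families on an algebraic surface,
Amer. J. Math. 90 (1968).

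\bibitem{Mac} I. G. Macdonald, Notes on Schubert polynomials, LaCIM,
Montr\'eal (1991).

\bibitem{Pet} A. Petrov, Decomposition of de Rham complex for quasi-$F$-split
varieties, arXiv:2502.13356.

\bibitem{IY} R. Ishizuka and S. Yoshikawa, Hodge--Tate splitting and
Akizuki--Nakano vanishing in positive characteristic, arXiv:2609.00567.

\bibitem{DI} P. Deligne and L. Illusie, Rel\`evements modulo $p^2$ et
d\'ecomposition du complexe de de Rham, Invent. Math. 89 (1987).

\bibitem{Hara} N. Hara, A characterization of rational singularities in terms of
injectivity of Frobenius maps, Amer. J. Math. 120 (1998).

\bibitem{Katz} N. Katz, Nilpotent connections and the monodromy theorem,
Publ. Math. IH\'ES 39 (1970).

\end{thebibliography}
\end{document}
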